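\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem*{kron}{Kronheimer's theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\cham}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[A positive Kirillov formula]
{A positive Kirillov formula for all irreducible characters of reductive Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_\R$ be a linear real reductive Lie group. W.~Rossmann proved that the
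character of a tempered representation of $G_\R$ is the Fourier transform of
the Liouville measure of real coadjoint orbits. The known formulas for general
characters involve signed or complex densities on contours which matter only
up to homology. In this article we prove that the character of \emph{every}
irreducible admissible representation is the Fourier transform of a canonical
\emph{positive} measure on complex coadjoint orbits (Theorem \ref{main}).
The measure is the volume of the characteristic cycle of the representation in
P.~Kronheimer's hyperk\"ahler metric. Its distance from the real orbits is
bounded by the Langlands exponent. It follows that Kirillov's formula holds on
the whole unitary dual with a uniform relative error (Theorem \ref{uniform}).
We compute the measures for $SL(2,\R)$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G_\R$ be a real form of a connected complex reductive group, such as
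$GL(n,\R)$, $U(p,q)$ or $Sp(n,\R)$, and let $\pi$ be an irreducible admissible
representation of $G_\R$. Pull the character of $\pi$ back to the Lie algebra
$\g g_\R$ and multiply it by the square root of the Jacobian of $\exp$.
Near the origin the result is an invariant eigendistribution $\theta_\pi$ on
$\g g_\R$. If $\pi$ is tempered, Kirillov's formula says that
\begin{equation} \label{kirillov}
\theta_\pi(X) = \int e^{\langle X,\xi\rangle}\, dm(\xi),
\end{equation}
where $m$ is the Liouville measure of a finite union of coadjoint orbits in
$i\g g_\R^*$. Since $m$ is positive, it can be read as a density of states,
and the integral can be estimated without regard to cancellation.

For non-tempered $\pi$ one has to leave $i\g g_\R^*$, because $\theta_\pi$
grows exponentially already for the trivial representation of $SL(2,\R)$.
The known substitutes for (\ref{kirillov}) are contour integrals in the
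complex coadjoint orbit, and they give up positivity.

In this article we show that (\ref{kirillov}) holds for every $\pi$, with a
canonical positive measure $m=m_\pi$. Suppose for simplicity that the
infinitesimal character $\lambda$ is real and regular. The localization of
$\pi$ on the flag variety $\B$ has a characteristic cycle, which is an
effective algebraic cycle in $T^*\B$. There is a hyperk\"ahler metric on
$T^*\B$ with K\"ahler class $\lambda$, and in another of its complex structures
this manifold is the complex coadjoint orbit of $\lambda$. The measure $m_\pi$
is the Riemannian volume of the characteristic cycle, regarded as a measure on
that orbit.

For tempered $\pi$ this is the classical measure. In general $m_\pi$ lives in a
tube around $i\g g_\R^*$ whose base is the convex hull of the Langlands
exponents of $\pi$. In particular, one tube contains the measures of all
unitary representations.

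Throughout, $\conv$ denotes the convex hull and $B_R$ the closed ball of radius
$R$ about the origin. The letter $C$ stands for a constant which may change
from line to line.

\section{Preliminary results} \label{prelim}

Let $G_\C$ be a connected complex reductive group defined over $\R$, and let
$G_\R$ be an open subgroup of its group of real points. Their Lie algebras are
$\g g$ and $\g g_\R$. For $\xi\in\g g$ we write $\xi=\re\xi+i\im\xi$ with
$\re\xi,\im\xi\in\g g_\R$. Fix a Cartan involution $\vartheta$. It gives a
decomposition $\g g=\g k\oplus\g p$, a maximal compact subgroup
$K_\R\subset G_\R$ with complexification $K_\C$, and a compact form
$U\subset G_\C$ with Lie algebra $\g u=\g k_\R\oplus i\g p_\R$.

Let $X\mapsto X^*$ be the conjugation of $\g g$ with respect to
$\g q=i\g u=i\g k_\R\oplus\g p_\R$. Elements of $\g q$ are called Hermitian.
We identify $\g g^*$ with $\g g$ by a symmetric form $\langle\,,\rangle$ which
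is invariant under $G_\C$ and $\vartheta$ and positive definite on $\g q$.
We put $|X|^2=\langle X,X^*\rangle$.

Let $\B$ be the flag variety and $n=\dim_\C\B$. A point $x\in\B$ is a Borel
subalgebra $\g b_x$ with nilradical $\g n_x$. The universal Cartan algebra is
$\g h=\g b_x/\g n_x$, and the positive roots are those occurring in
$\g g/\g b_x$. Each $\lambda\in\g h$ has a unique representative
$\lambda_x\in\g b_x\cap\g b_x^*$. Let $\g h_0\subset\g h$ be the real form on
which $\lambda_x$ is Hermitian, and let $\cham\subset\g h_0$ be the open
dominant chamber. We always write
$$
\lambda=a+i\eta,\qquad a,\eta\in\g h_0 .
$$

Let $\Omega_\lambda\subset\g g$ be the set where all invariant polynomials take
the same values as at $\lambda_x$. Put
$$
\tilde{\g g}=\{(x,\beta);\ x\in\B,\ \beta\in\g b_x\},\qquad
Z_\lambda=\{(x,\beta);\ \beta\in\lambda_x+\g n_x\}.
$$
Thus $Z_0=T^*\B$. The map $\beta:Z_\lambda\to\Omega_\lambda$ is projective, and
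it is an isomorphism over the dense orbit of regular elements. For regular
$\lambda$ it identifies $Z_\lambda$ with the orbit $\Omega_\lambda$.
We normalize the symplectic form $\sigma$ of $Z_\lambda$ so that its pullback
under $(g,Y)\mapsto g\cdot(x,Y)$ is
\begin{equation} \label{sigma}
\pm\, i\, d\langle Y,g^{-1}dg\rangle,\qquad g\in G_\C,\ Y\in\lambda_x+\g n_x.
\end{equation}
The sign is fixed by Kronheimer's theorem below. The Liouville measure of a
regular orbit in $i\g g_\R$ is $|\sigma^n|/((2\pi)^n n!)$.

For a smooth compactly supported density $\phi$ on $\g g_\R$ put
$\hat\phi(\xi)=\int e^{\langle X,\xi\rangle}\phi(X)$. This entire function
decays rapidly on sets where $\re\xi$ is bounded. So a measure $m$ of
polynomial growth carried by such a set has a Fourier transform
$\hat m(\phi)=\int\hat\phi\,dm$.

\vskip5pt

Formula (\ref{kirillov}) is due to A.~Kirillov for compact groups and to
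W.~Rossmann \cite{R1}, \cite{R2} for tempered representations, after work of
M.~Duflo \cite{Du}. W.~Rossmann \cite{R3}, \cite{R4} then represented general
characters by contour integrals. One such contour is the signed sum given by
the expansion of $\pi$ in standard representations (see \cite{Ha}).
W.~Schmid and K.~Vilonen \cite{SV1} integrate a complex-valued form over the
characteristic cycle of a $G_\R$-equivariant sheaf on $\B$. In \cite{SV2} they
obtain this cycle from the algebraic characteristic cycle by a limiting
process. M.~Libine \cite{L} extended their formula to the representations
which M.~Kashiwara and W.~Schmid \cite{KS} attach to other $G_\C$-varieties.

B.~Harris and Y.~Oshima \cite{HO} pointed out that the formula of \cite{SV1}
does not reduce to (\ref{kirillov}) in the tempered case, and that applications
call for a formula which is uniform in $\pi$. They constructed suitable
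contours for the unitary representations attached to semisimple orbits in the
good range.

Our approach has two other sources. M.~Vergne \cite{Ve} explained the
Kostant-Sekiguchi correspondence as a change of complex structure on a
hyperk\"ahler manifold. This was extended to all real orbits by O.~Biquard
\cite{Bq2}; see also \cite{Bie}. S.~Gukov and E.~Witten \cite{GW} proposed to
view Harish-Chandra modules as Lagrangian branes in $\Omega_\lambda$, related
to $\mathcal D$-modules by such a change of complex structure, and they worked
out the case of $SL(2,\R)$. Theorem \ref{main} establishes this picture at the
level of characters.

\vskip5pt

We now state the results that we use. Call $x\in\B$ \emph{adapted} if the
Cartan subalgebra $\g c=\g b_x\cap\g b_x^*$ is $\vartheta$-stable. Each of the
finitely many $K_\C$-orbits in $\B$ contains an adapted point \cite{Ma}.
For adapted $x$ write $\g c=\g t\oplus\g a$ with $\g t\subset\g k$ and
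$\g a\subset\g p$. Let $\g m\oplus\g a$ be the centralizer of $\g a$, and
choose a real parabolic subgroup $P=M_\R\exp(\g a_\R)\exp(\g n_P)$.
If $\eta_x\in\g a_\R$, then
\begin{equation} \label{decomp}
\lambda_x=\lambda_t+\nu+i\eta_x,\qquad \lambda_t\in i\g t_\R,\quad \nu\in\g a_\R .
\end{equation}
For such $\lambda$, with $a\in\cham$, define a distribution on $\g g_\R$ by
\begin{equation} \label{S}
S(x,\lambda)(\phi)=\int_{K_\R}\int_{M_\R\cdot\lambda_t}\int_{i\g n_P}
\hat\phi\bigl(\Ad(k)(\xi+\nu+i\eta_x+Y)\bigr)\,dY\,d\xi\,dk .
\end{equation}
Here $d\xi$ is the Liouville measure. The Haar measure $dY\,dk$ is normalized,
independently of $\lambda$, so that $dY\,d\xi\,dk$ gives the Liouville measure
of $G_\R\cdot(\lambda_t+i\eta_x)$ whenever this orbit is regular.

\vskip3pt
\noindent (A) \emph{Standard characters}
(\cite{Du}, \cite{R1}, \cite{R2}, \cite{R3}; see Section 2 of \cite{Ha}).
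The distribution $S(x,\lambda)$ is continuous in $\lambda$ and extends
continuously to $a\in\overline\cham$. Suppose that $\delta$ is a discrete
series representation of $M_\R$, or a possibly zero limit of discrete series,
with parameter $\lambda_t$ and with the positive system given by $x$. Then
$S(x,\lambda)$ is the character on $\g g_\R$ of the standard representation
$\Ind_P^{G_\R}(\delta\otimes e^{\nu+i\eta_x})$.

\vskip3pt
\noindent (B) \emph{Localization} (\cite{BB1}, \cite{HMSW}, \cite{Vo}).
Let $a\in\overline\cham$, and let $\mathcal D_a$ be the sheaf of twisted
differential operators on $\B$ with infinitesimal character $a$.
The functor $\Gamma$ is exact on $K_\C$-equivariant coherent
$\mathcal D_a$-modules. Each irreducible Harish-Chandra module with
infinitesimal character $a$ is $\Gamma(\g M)$ for a unique irreducible $\g M$.
The Grothendieck group is generated by the direct images $\g I(Q,\tau)$ of rank
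one equivariant twisted connections $\tau$ on $K_\C$-orbits $Q$.

The module $\Gamma(\g I(Q,\tau))$ has the character of a standard representation
as in (A), with $\lambda=a$ and $x\in Q$ adapted. Every standard representation
of the Langlands classification with infinitesimal character $a$ occurs in this
way. If $a$ is regular, its Langlands quotient corresponds to a module $\g M$
with support $\overline Q$.

\vskip3pt
Finally, consider Nahm's equations for $T=(T_1,T_2,T_3):[0,\infty)\to\g q^3$:
\begin{equation} \label{nahm}
\dot T_1=-i[T_2,T_3],\qquad \dot T_2=-i[T_3,T_1],\qquad \dot T_3=-i[T_1,T_2].
\end{equation}
Let $\M_\lambda$ be the set of solutions which converge to $(a_x,\eta_x,0)$ for
some $x\in\B$. The following is proved in \cite{Kr}; see also \cite{Bie}.

\begin{kron}
Let $\lambda$ be regular. Then $\M_\lambda$ is a hyperk\"ahler manifold, with
complex structures $I_j$ and K\"ahler forms $\omega_j$, $j=1,2,3$.
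The group $U$ preserves this structure, and its moment maps are $T_j(0)$.
The map $\Phi=T_1(0)+iT_2(0)$ is an $I_3$-holomorphic diffeomorphism onto
$\Omega_\lambda$, and $\Phi^*\sigma=\omega_1+i\omega_2$.
The metric is a quotient of the $L^2$ metric. In particular, the vector field
generated by $X\in\g u$ has squared length at most
$$
\int_0^\infty\Bigl(|\dot\gamma|^2+\sum_j|[\gamma,T_j]|^2\Bigr)dt
$$
for every compactly supported $\gamma:[0,\infty)\to\g u$ with $\gamma(0)=X$.
\end{kron}

\section{Setup}

Put $A=T_1$ and $\beta=T_2+iT_3$. Then (\ref{nahm}) becomes
\begin{equation} \label{nahm2}
\dot A=\tfrac12[\beta,\beta^*],\qquad \dot\beta=[A,\beta].
\end{equation}
As functions on $\M_\lambda$, the letters $A$ and $\beta$ denote the values at
$t=0$. The three functions $|T_j|^2$ have the same derivative in $t$.
Therefore on $\M_\lambda$
\begin{equation} \label{norms}
|A|^2-|a|^2=\tfrac12\bigl(|\beta|^2-|\eta|^2\bigr)\ge0,\qquad
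|\Phi|^2=|\beta|^2+|a|^2 .
\end{equation}
Since $\ddot T_1=\bigl((\ad T_2)^2+(\ad T_3)^2\bigr)T_1$, and similarly for
$T_2$ and $T_3$, the bounded functions $|T_j|^2$ are convex, hence
non-increasing. Take for $\gamma$ in Kronheimer's theorem a fixed cutoff
function times $X$. The moment map equation then gives
\begin{equation} \label{dT}
\|dT_j(0)\|\le C\,(1+|\beta|+|\lambda|)
\end{equation}
in the hyperk\"ahler metric, with $C$ independent of $\lambda$.

O.~Biquard \cite{Bq1} identified $(\M_\lambda,I_1)$ with $Z_\eta$. We need this
identification to depend smoothly on $\lambda$, so we give a proof.
On $\g q\times\bigcup_{\eta\in\g h_0}Z_\eta$ consider the system
\begin{equation} \label{lift}
\dot A=\tfrac12[\beta,\beta^*],\qquad \dot z=A\cdot z,\qquad z=(x,\beta),
\end{equation}
where $A\cdot z$ is the infinitesimal action. This system lifts (\ref{nahm2}).
The points $(a_x,x,\eta_x)$, $x\in\B$, will be called its
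\emph{equilibria with parameter $\lambda$}. Put
$$
\mathcal P=\{\lambda\in\g h;\ \alpha(\lambda)\notin(-\infty,0]
\text{ for all positive roots }\alpha\}.
$$
This is an open set of regular elements containing $\cham+i\g h_0$.

\begin{lem} \label{ident}
For $\lambda\in\mathcal P$ and $z\in Z_\eta$ there is a unique
$A=A(z,\lambda)\in\g q$ such that the trajectory of (\ref{lift}) through
$(A,z)$ converges to an equilibrium with parameter $\lambda$.
The function $A(z,\lambda)$ is smooth in $(z,\lambda)$. The resulting map
$Z_\eta\to(\M_\lambda,I_1)$ is biholomorphic and identifies $\sigma$ with
$\omega_2+i\omega_3$.
\end{lem}

\begin{proof}
The linearization of (\ref{lift}) at $(a_x,x,\eta_x)$ vanishes in the Cartan
directions and splits over the positive roots. Let $E$ be a root vector for
$\alpha>0$, and put $b=\alpha(a)$, $e=\alpha(\eta)$, $r=|\alpha(\lambda)|$.
In the complex coordinates $(y,p,q)$ given by
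$$
A=a_x+qE+\bar qE^*,\qquad z=\exp(yE)\cdot(x,\eta_x+\bar pE^*),
$$
the linearization is
$$
\dot y=by+q,\qquad \dot p=-bp+eq,\qquad \dot q=\tfrac12(ep+e^2y).
$$
Its matrix $N$ has eigenvalues $0,r,-r$. So the equilibria form a normally
hyperbolic manifold $\B\times\mathcal P$. By the stable manifold theorem
\cite{HPS}, the points whose trajectories converge to such an equilibrium form
a smooth manifold $\W$, on which the limit map is a submersion. The part
$\W_\lambda$ with parameter $\lambda$ has real dimension $4n$, as do
$\M_\lambda$ and $Z_\eta$. We regard $\M_\lambda$ as a submanifold of $\g q^3$
by means of $T\mapsto T(0)$. Let $F:\W_\lambda\to\M_\lambda$ forget $x$, and
let $\Psi:\W_\lambda\to Z_\eta$ forget $A$.

At an equilibrium, the tangent space of $\W_\lambda$ is the sum of the planes
$\ker N(N+r)$. Forgetting $x$ kills a non-zero vector only if $e=0$. That
vector is a multiple of $(1,0,0)$, and it is unstable because then $b>0$.
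Forgetting $A$ kills only the multiples of $(0,0,1)$, and the first coordinate
of $N(N+r)(0,0,1)$ is $b+r>0$. Hence $F$ and $\Psi$ are local diffeomorphisms
at the equilibria.

The map $F$ is bijective on the compact sets of equilibria, so it is a
diffeomorphism between neighborhoods of these sets. It commutes with the flows,
and every trajectory enters these neighborhoods. A lift of the tail of a
solution extends back to $t=0$, since $\B$ is compact. Thus $F$ is a
diffeomorphism, and we view $\Psi$ as a map on $\M_\lambda$.

The complex moment map $\beta$ is $I_1$-holomorphic, and $\M_\lambda$ is
connected. Since the image of $\Psi$ has interior, $\beta$ is regular on a
dense open subset of $\M_\lambda$. On this subset $\Psi$ is a holomorphic
function of $\beta$. By equivariance it is a local isomorphism there onto an
open part of a $G_\C$-orbit. The forms $\omega_2+i\omega_3$ and $\Psi^*\sigma$
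have the same moment map, so they agree on this subset. By continuity $\Psi$ is
holomorphic and symplectic everywhere, hence a local isomorphism. It is proper
by (\ref{norms}), and $Z_\eta$ is simply connected. So $\Psi$ is an
isomorphism. Finally, the smooth map $\W\to\{(z,\lambda);\ z\in Z_\eta\}$ is a
diffeomorphism on each fiber over $\mathcal P$, so its inverse is smooth.
\end{proof}

From now on we work on $Z_\eta$. It carries the K\"ahler form
$\omega_\lambda=\omega_1$ and the diffeomorphism
$$
\Phi_\lambda:Z_\eta\to\Omega_\lambda,\qquad
\Phi_\lambda(z)=A(z,\lambda)+\tfrac i2(\beta+\beta^*).
$$
Put $Z_\eta^{\g p}=\{(x,\beta)\in Z_\eta;\ \beta\in\g p\}$. This variety is
isotropic for $\sigma$: over each $K_\C$-orbit in $\B$, take $g\in K_\C$ and
$Y\in\g p$ in (\ref{sigma}). Hence on its smooth subvarieties
\begin{equation} \label{onp}
\omega_2=\omega_3=0,\qquad \Phi_\lambda^*\sigma=\omega_\lambda,\qquad
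\re\Phi_\lambda=\tfrac12(A-\vartheta A).
\end{equation}

No closed formula for $A(z,\lambda)$ will be needed. The following estimates
take its place. They rest on a convexity property of Nahm's equations which
goes back to S.~Donaldson \cite{Do}.

\begin{lem} \label{est}
Let $\lambda=a+i\eta$ with $a\in\cham$, and let $z=(x,\beta)\in Z_\eta$.
\begin{enumerate}
\item $|A(z,\lambda)-a_x|\le|\beta-\eta_x|$.
\item Let $\lambda'=a'+i\eta'$ with $a'\in\cham$, and let
$z'=(x',\beta)\in Z_{\eta'}$ have the same $\beta$. Choose a Cartan subalgebra
of $\g g$ in $\g b_x\cap\g b_{x'}$. Let $\tilde a$ and $\tilde a'$ be its
elements congruent to $a_x$ modulo $\g n_x$ and to $a'_{x'}$ modulo
$\g n_{x'}$. Let $\Delta$ be a Hermitian conjugate of $\tilde a'-\tilde a$.
Then
$$
A(z',\lambda')-A(z,\lambda)\in\conv(U\cdot\Delta).
$$
In particular, $|A(z,a'+i\eta)-A(z,a+i\eta)|\le|a'-a|$.
\item Suppose that $\beta\in\g p$ and $x\in\overline{K_\C\cdot x_0}$, where
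$x_0$ is adapted. Let $\nu$ be the $\g p$-component of $a_{x_0}$. Then
$\re\Phi_\lambda(z)\in\conv(K_\R\cdot\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(A,\beta)$ be a matrix solution of (\ref{nahm2}). Let $k(t)$ be a vector
with $\dot k=Ak$ such that $k(0)$ is an eigenvector of $\beta(0)$. Then $k(t)$
is an eigenvector of $\beta(t)$, so $|\beta^*k|\ge|\beta k|$. Therefore
\begin{equation} \label{convex}
\frac{d^2}{dt^2}\log|k|=\frac{|\beta^*k|^2-|\beta k|^2}{2|k|^2}
+2\,\frac{|Ak|^2|k|^2-(Ak,k)^2}{|k|^4}\ \ge\ 0 .
\end{equation}
Now take the trajectory through $z$, and let $g(t)\in G_\C$ solve $\dot g=Ag$,
$g(0)=1$. Then $(x(t),\beta(t))=g(t)\cdot z$. Finite-dimensional
representations of $G_\C$ are given $U$-invariant inner products.

(1) Let $v$ be a $\g b_x$-eigenvector of weight $-\mu$ in such a
representation, and put $k=gv$. The derivative of $\log|k|$ is
$-\langle A(t),\mu_{x(t)}\rangle$. By (\ref{convex}) it increases to its limit
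$-\langle a,\mu\rangle$. So $\langle A(0),\mu_x\rangle\ge\langle a,\mu\rangle$
for all dominant weights $\mu$, and hence for all $\mu\in\overline\cham$.
Taking $\mu=a$ and using (\ref{norms}), we get
$$
|A-a_x|^2\le|A|^2-|a|^2=\tfrac12|\beta-\eta_x|^2 .
$$

(2) We claim that $g(t)=w(t)\exp(t\tilde a)$, where $w(t)^{\pm1}$ grow
subexponentially in every representation. Write $g=us$ with $u\in U$ and
$s\in\exp((\g h_0)_x+\g n_x)$. Then $\dot ss^{-1}$ is the projection of
$\Ad(u^{-1})A(t)$ along $\g u$. It tends to $a_x$, because $x(t)=ux$ and
$A(t)-a_{x(t)}\to0$. The matrix $w_0=s\exp(-ta_x)$ satisfies
$$
\dot w_0=(\dot ss^{-1}-a_x)\,w_0+[a_x,w_0].
$$
As $a$ is dominant, $w_0$ lies in the sum of the eigenspaces of $\ad a_x$ with
eigenvalues $\le0$. So $\frac d{dt}\log|w_0|\le o(1)$ for the Hilbert-Schmidt
norm. The dual representation gives the same bound for $w_0^{-1}$.
Moreover $\tilde a$ is conjugate to $a_x$ under $\exp(\g n_x)$, so
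$\exp(ta_x)\exp(-t\tilde a)$ stays in a compact subset of $G_\C$.
This proves the claim.

Define $A'$, $\beta'$, $g'$ in the same way for $z'$, and let $k=g'g^{-1}$ act
in the irreducible representation $V_\mu$ of highest weight $\mu$. We have
$\dot k=A'k-kA$ and $\beta'k-k\beta=0$. So (\ref{convex}) applies to the
representation $\operatorname{End}V_\mu$ of $G_\C\times G_\C$, and the
logarithm of the Hilbert-Schmidt norm of $k$ is convex. Apply this to
$V_{j\mu}$, divide by $j$ and let $j\to\infty$. It follows that
$f(t)=\log\|k(t)\|$ is convex, where $\|\cdot\|$ is the operator norm in
$V_\mu$.

Denote by $h_\mu(Y)$ the largest eigenvalue of $Y\in\g q$ in $V_\mu$. The
initial slope of $f$ is $h_\mu(A'(0)-A(0))$. By the claim, its slope at
infinity is $h_\mu(\Delta)$. Thus $h_\mu(A'(0)-A(0))\le h_\mu(\Delta)$ for all
$\mu$. Now $h_\mu(Y)=\max_{y\in\B}\langle Y,\mu_y\rangle$, and the rays through
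the points $\mu_y$ are dense in $\g q$. This gives (2).

(3) The map $(A,x,\beta)\mapsto(\vartheta A,\vartheta x,-\vartheta\beta)$
preserves the system (\ref{lift}), and it preserves the set of equilibria with
$a\in\cham$. So (2) applies with $z'=(\vartheta x,\beta)$ and $A'=\vartheta A$.
By (\ref{onp}) we obtain
$$
-2\re\Phi_\lambda(z)\in\conv(U\cdot\Delta(x)).
$$
Here $\Delta(x)$ is conjugate to $\vartheta\tilde a-\tilde a$, with $\tilde a$
taken in a $\vartheta$-stable Cartan subalgebra in $\g b_x$. For
$x\in K_\C\cdot x_0$ we may take $\Delta(x)=-2\nu$. The proof of (2), applied
to the constant solutions $(a_x,0)$ and $(\vartheta a_x,0)$, shows that
$$
h_\mu(\Delta(x))=\sup_{t>0}\ t^{-1}\log\|\exp(t\vartheta a_x)\exp(-ta_x)\| .
$$
This is lower semicontinuous in $x$. So $h_\mu(\Delta(x))\le h_\mu(-2\nu)$ on
$\overline{K_\C\cdot x_0}$, and
$\re\Phi_\lambda(z)\in\g p_\R\cap\conv(U\cdot\nu)$. The last set equals
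$\conv(K_\R\cdot\nu)$. Indeed, for $Y\in\g p_\R$ the maximum of
$\langle Y,\cdot\rangle$ on $U\cdot\nu$ is attained at a point of
$K_\R\cdot\nu$ lying in a common closed Weyl chamber with $Y$.
\end{proof}

Next we pass to singular parameters. Let $\varpi_a$ be the $U$-invariant closed
$(1,1)$-form on $\B$ with moment map $x\mapsto a_x$, pulled back to $Z_\eta$.
It is linear in $a$.

\begin{lem} \label{pot}
For $a\in\cham$ we have $\omega_\lambda=\varpi_a+dd^c\psi_\lambda$, where
$\psi_\lambda$ is smooth and $|\psi_\lambda|\le C|\beta|$ with $C$ independent
of $\lambda$. For fixed $\eta$, the functions $\Phi_\lambda$ and $\psi_\lambda$
extend continuously to $a\in\overline\cham$, locally uniformly on $Z_\eta$.
\end{lem}

\begin{proof}
The space $Z_\eta$ retracts onto the $U$-orbit $\{(x,\eta_x)\}$. The moment map
$A-a_x$ of $\omega_\lambda-\varpi_a$ vanishes on this orbit. So the form
restricts to zero there, and it is exact. The map $Z_\eta\to\g g$ is projective
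and generically injective, and the canonical bundle of $Z_\eta$ is trivial.
Hence $H^1(Z_\eta,\mathcal O)=0$ by the Grauert-Riemenschneider vanishing
theorem and Cartan's Theorem B. It follows that
$\omega_\lambda-\varpi_a=dd^c\psi_\lambda$. We take $\psi_\lambda$ to be
$U$-invariant and zero on $\{(x,\eta_x)\}$.

Comparing moment maps, we get
$d\psi_\lambda(Y\cdot z)=c_0\langle A-a_x,Y\rangle$ for $Y\in\g q$, with a
universal constant $c_0$. (Two equivariant moment maps differ by a central
constant, and for central $Y$ both sides vanish at $(x,\eta_x)$.)
Fix $H\in\cham$ with $\alpha(H)\ge1$ for all $\alpha>0$. Then
$$
\psi_\lambda(z)=-c_0\int_0^\infty
\bigl\langle A(e^{sH_x}\cdot z,\lambda)-a_x,\,H_x\bigr\rangle\,ds .
$$
By Lemma \ref{est} the integrand is bounded by $Ce^{-s}|\beta|$, and both the
integrand and $\Phi_\lambda$ are uniformly Lipschitz in $a$. The assertions
follow.
\end{proof}

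Thus for all $a\in\overline\cham$ we have a proper continuous map
$\Phi_\lambda:Z_\eta\to\Omega_\lambda$ and a closed positive current
$\omega_\lambda$ with continuous local potentials. Lemma \ref{est}(3) and
(\ref{norms}) remain true by continuity. Let $\Lambda$ be an effective
algebraic cycle of dimension $n$ in $Z_\eta^{\g p}$. By the theory of Bedford
and Taylor, $\omega_\lambda^n\wedge[\Lambda]$ is a positive measure. It is
weakly continuous under locally uniform convergence of the potentials
(\cite{De}, Chapter III, Section 3). We define
\begin{equation} \label{measure}
m(\Lambda,\lambda)=\frac1{(2\pi)^n\,n!}\,
(\Phi_\lambda)_*\bigl(\omega_\lambda^n\wedge[\Lambda]\bigr),
\end{equation}
and we extend this linearly to all cycles. Degrees of cycles are taken in a
fixed projective embedding of
$\B\times\mathbb P(\g g\oplus\C)\supset\tilde{\g g}$.

\begin{lem} \label{growth}
Let $a\in\overline\cham$ and let $\Lambda$ be effective.
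\begin{enumerate}
\item $m(\Lambda,\lambda)(B_R)\le C\deg(\Lambda)R^n$ for all $R>0$, with $C$
independent of $\Lambda$ and $\lambda$.
\item The Fourier transform $\hat m(\Lambda,a+i\eta)$ is defined and is
continuous in $a\in\overline\cham$.
\item Let $a\in\cham$ and $\eta_j\to\eta$. Let
$\Lambda_j\subset Z_{\eta_j}^{\g p}$ be effective cycles of bounded degree which
converge to $\Lambda$ as currents on $\tilde{\g g}$. Then
$\hat m(\Lambda_j,a+i\eta_j)\to\hat m(\Lambda,a+i\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
The symmetry $T(t)\mapsto sT(st)$ multiplies $\lambda$, $\beta$, $\Phi$ and
$\omega$ by $s$, and it preserves degrees. So in (1) we may assume $R=1$.
By (\ref{norms}), only $|\lambda|\le1$ and $|\beta|\le1$ contribute.
Cover $\B$ by finitely many open Bruhat cells. Over each of them
$\tilde{\g g}\to\g h$ is a trivial fibration with fiber $\C^{2n}$. On a fixed
ball in $\C^{2n}$, the current $\omega_\lambda$ has a uniformly bounded
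potential by Lemma \ref{pot}, and $\Lambda$ has Euclidean volume at most
$C\deg\Lambda$. The Chern-Levine-Nirenberg inequality (\cite{De}, loc.\ cit.)
gives (1).

All the measures are carried by $\{|\re\xi|\le|a|\}$, by Lemma \ref{est}(3).
Together with (1), this shows that the integrals of $\hat\phi$ converge and
have uniformly small tails. So it is enough to check weak convergence of the
measures. In (2) it follows from Lemma \ref{pot}. In (3), Lemma \ref{ident}
shows that the maps $\Phi_{a+i\eta}$ and the forms $\omega_{a+i\eta}$,
$\eta\in\g h_0$, are restrictions of one continuous map and one continuous form
on $\tilde{\g g}$. Convergence of positive currents then suffices.
\end{proof}

The character formula will be obtained in three steps:
\begin{itemize}
\item Degenerate a smooth twisted conormal bundle to the characteristic cycle
of a standard module.
\item Vary the K\"ahler class until $\Phi$ maps this bundle onto a real
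coadjoint orbit, and compare the two integrals by Stokes' theorem.
\item Pass to singular parameters by Lemma \ref{growth}, and to irreducible
modules by additivity.
\end{itemize}

\section{Statement of the main results}

Let $\pi$ be an irreducible admissible representation of $G_\R$. Its
infinitesimal character has a unique representative $\lambda=a+i\eta$ such that
$a\in\overline\cham$ and $\alpha(\eta)\ge0$ for all positive roots with
$\alpha(a)=0$. We denote by $\nu_\pi\in\g p_\R$ the real part of its continuous
Langlands parameter. It is defined up to $K_\R$-conjugacy, it satisfies
$|\nu_\pi|\le|\lambda|$, and it vanishes exactly when $\pi$ is tempered.

If $\eta=0$, we let $Ch(\pi)\subset T^*\B$ be the characteristic cycle of the
irreducible $\mathcal D_a$-module $\g M$ which corresponds to $\pi$ by (B).

In general we use the reduction to real infinitesimal character (\cite{SpV};
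see also the proof of Theorem 16.10 in \cite{Kn}). Let $\zeta\in\g p_\R$ be the
imaginary part of the continuous Langlands parameter. Let $L_\C$, $L_\R$ and
$\g l$ be its centralizers. Then $\pi$ is parabolically induced from
$\pi_L\otimes e^{i\zeta}$, where $\pi_L$ is an irreducible representation of
$L_\R$ with real infinitesimal character and $\nu_{\pi_L}=\nu_\pi$. The pair
$(\zeta,\pi_L)$ is unique up to $K_\R$-conjugacy.

The set $\B_L=\{x\in\B;\ \eta_x=\zeta\}$ is a copy of the flag variety of
$\g l$. This identifies the universal Cartan algebras of $\g l$ and $\g g$, and
$\pi_L$ has infinitesimal character $a$. The map
\begin{equation} \label{levi}
G_\C\times_{L_\C}\tilde{\g l}\longrightarrow\tilde{\g g},\qquad
[g,(x,Y)]\mapsto g\cdot(x,\zeta+Y),
\end{equation}
is an isomorphism over the open subset of $\g h$ where no root outside $\g l$
vanishes. In particular $Z_\eta\simeq G_\C\times_{L_\C}T^*\B_L$. For a
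$(K_\C\cap L_\C)$-invariant cycle $\Sigma$ in $\tilde{\g l}$, let $\Ind\Sigma$
be the image of $K_\C\times_{K_\C\cap L_\C}\Sigma$. We set
$$
Ch(\pi)=\Ind Ch(\pi_L),\qquad m_\pi=m(Ch(\pi),\lambda).
$$
Thus $Ch(\pi)$ is an effective $K_\C$-invariant cycle of dimension $n$ in
$Z_\eta^{\g p}$.

\begin{thm} \label{main}
For every irreducible admissible representation $\pi$ of $G_\R$,
\begin{equation} \label{formula}
\theta_\pi(\phi)=\int_{\Omega_\lambda}\hat\phi\;dm_\pi
=\frac1{(2\pi)^n\,n!}\int_{Ch(\pi)}(\hat\phi\circ\Phi_\lambda)\;\omega_\lambda^n .
\end{equation}
The measure $m_\pi$ has the following properties.
\begin{enumerate}
\item It is positive and $K_\R$-invariant, and $m_\pi(B_R)\le CR^n$ for all
$R>0$, with $C$ independent of $\pi$.
\item It is carried by the tube $i\g g_\R+\conv(K_\R\cdot\nu_\pi)$.
If $\lambda$ is regular, the base of this tube cannot be replaced by a smaller
convex set.
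\item If $\lambda$ is regular, then $(2\pi)^n m_\pi$ is the Riemannian volume of
the cycle $\Phi_\lambda(Ch(\pi))$. This cycle is special Lagrangian, hence
volume minimizing, for Kronheimer's metric on $\Omega_\lambda$.
\item If $\lambda$ is regular, then $Ch(\pi)$ is the only $K_\C$-invariant
algebraic cycle of dimension $n$ in $Z_\eta^{\g p}$ for which (\ref{formula})
holds.
\end{enumerate}
\end{thm}

\begin{rem}
For tempered $\pi$ the measure $m_\pi$ lives on $i\g g_\R$, where the Fourier
transform is injective. So (\ref{formula}) is then exactly Rossmann's formula.
That formula enters our proof through (A); we do not reprove it.
\end{rem}

\begin{rem}
For $X\in\g k_\R$ we have $\langle X,\Phi_\lambda\rangle=\langle X,A\rangle$ on
$Ch(\pi)$. The integrand of (\ref{formula}) then becomes the equivariant Chern
character $e^{\langle X,A\rangle+\omega_\lambda/2\pi}$. In this sense the
hyperk\"ahler structure extends a Riemann-Roch-Hirzebruch integral from
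$\g k_\R$ to $\g g_\R$. Summing over composition factors, we get a positive
measure for every representation of finite length. This applies to each of the
cohomology groups whose alternating sum is considered in \cite{L}.
\end{rem}

Positivity allows us to return to the real dual space with a controlled error.
Let $\overline m_\pi$ be the image of $m_\pi$ under $\xi\mapsto i\im\xi$. It is
a positive measure on $i\g g_\R$. For $R>0$ define the rescaled density
$\phi_R$ by $\hat\phi_R(\xi)=\hat\phi(\xi/R)$.

\begin{thm} \label{uniform}
There is a constant $c$, and for each $\phi$ a constant $C_\phi$, with the
following property. For every irreducible admissible $\pi$ and every $R>0$ with
$R\ge c|\lambda|$,
\begin{equation} \label{error}
\Bigl|\theta_\pi(\phi_R)-\int_{i\g g_\R}\hat\phi(\xi/R)\,d\overline m_\pi(\xi)\Bigr|
\ \le\ C_\phi\,\frac{|\nu_\pi|}R\;m_\pi(B_R).
\end{equation}
In particular, the error relative to $m_\pi(B_R)$ is $O(1/R)$ uniformly on the
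unitary dual.

Let $\pi_j$ be irreducible unitary representations with infinitesimal
characters $\lambda_j$, and let $R_j\to\infty$ with $R_j\ge c|\lambda_j|$.
Then a subsequence of the distributions
$\phi\mapsto\theta_{\pi_j}(\phi_{R_j})/m_{\pi_j}(B_{R_j})$ converges to the
Fourier transform of a non-zero invariant positive measure on a finite union of
coadjoint orbits in $i\g g_\R$.
\end{thm}

\section{Proof of Theorem \ref{main}}

Let $x$ be adapted. Call $\zeta\in\g a$ \emph{generic} if its centralizer is
$\g m\oplus\g a$. For generic $\zeta$ put
$$
\Lambda(x,\zeta)=K_\C\cdot\bigl(\{x\}\times(\zeta+\g n_x\cap\g m\cap\g p)\bigr)
\ \subset\ \tilde{\g g}.
$$
By (\ref{levi}) this is a fiber bundle over the closed orbit $K_\C\cdot\zeta$,
whose dimension is half that of $G_\C\cdot\zeta$. The fiber is the conormal
bundle of a closed orbit in the flag variety of $\g m$. So $\Lambda(x,\zeta)$
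is a smooth closed subvariety of dimension $n$. These varieties form finitely
many algebraic families, so their degrees are bounded.

We also have
\begin{equation} \label{twisted}
\Lambda(x,\zeta)=K_\C\cdot\bigl(\{x\}\times(\zeta+\g n_x\cap\g p)\bigr).
\end{equation}
Indeed, $\g n_x\cap\g p$ lies in the nilpotent algebra
$\g n'=\g n_x\cap\vartheta\g n_x$. The operator $\ad\zeta$ exchanges
$\g n'\cap\g k$ and $\g n'\cap\g p$, and it is invertible modulo
$\g n'\cap\g m$. By induction on the central series of $\g n'$, the components
outside $\g m$ can be removed by the action of $\exp(\g n'\cap\g k)$.

The next lemma combines results of A.~Beilinson and J.~Bernstein and of
V.~Ginzburg. W.~Schmid and K.~Vilonen use a real analogue in \cite{SV1}.

\begin{lem} \label{limit}
Let $Q=K_\C\cdot x$. There is a generic $\kappa\in\g a_\R$ such that
$\Lambda(x,s\kappa)$ converges as a current, for $s\to0$, to a cycle
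$\Sigma_Q$ in $T^*\B$. This cycle is $\overline{T^*_Q\B}$ plus conormal
varieties of orbits in the boundary of $Q$. For every $\tau$ we have
$Ch(\g I(Q,\tau))=\Sigma_Q$.
\end{lem}

\begin{proof}
Let $\mu$ be a regular dominant weight, chosen so that
$\kappa=\mu_x-\vartheta\mu_x$ is generic. The line bundle on $\B$ with weight
$\kappa$ at $x$ has a $K_\C$-invariant section $f$ over $\overline Q$ which
vanishes exactly on the boundary of $Q$. This is Lemma 3.5.2 of \cite{BB2} and
its proof: $f$ is the pullback of an extremal Pl\"ucker coordinate under
$y\mapsto(y,\vartheta y)$.

Trivialize this line bundle over an affine open set, and extend $f$ to a
function there. The trivialization identifies the twisted cotangent bundles
with $T^*\B$. By (\ref{twisted}), $\Lambda(x,s\kappa)$ is the part over $Q$ of
the zero set of the moment map of $K_\C$. So it becomes
$T^*_Q\B\pm s\,d\log f$. This algebraic family converges as a current to its
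specialization at $s=0$, which has the stated form. By Theorem 3.2 of
\cite{Gi}, the specialization is the characteristic cycle of the direct image
of any regular holonomic module on $\{f\ne0\}$ with characteristic cycle
$T^*_Q\B$. Locally $\g I(Q,\tau)$ is such a direct image.
\end{proof}

The main step is the following.

\begin{prop} \label{key}
Let $x$ be adapted, let $\lambda=a+i\eta$ with $a\in\cham$, and suppose that
$\eta_x$ is a generic element of $\g a_\R$. Then
$\hat m(\Lambda(x,\eta_x),\lambda)=S(x,\lambda)$.
\end{prop}

\begin{proof}
Put $\Lambda=\Lambda(x,\eta_x)\subset Z_\eta^{\g p}$. In the notation of
(\ref{decomp}), define $\lambda_s\in\g h$ for $0\le s\le1$ by
$$
(\lambda_s)_x=\ell_s=\lambda_t+s\nu+i\eta_x .
$$
A positive root vanishing on $\eta_x$ vanishes on $\g a$, so it is positive on
$\ell_s$. Hence $\lambda_s\in\mathcal P$, although its real part may leave
$\cham$. By Lemma \ref{ident}, the maps $\Phi_s=\Phi_{\lambda_s}$ and the
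K\"ahler forms $\omega_{\lambda_s}$ on the fixed manifold $Z_\eta$ depend
smoothly on $s$.

We first prove that on $\Lambda$
\begin{equation} \label{bounds}
|\re\Phi_s|\le s|\nu|,\qquad |\partial_s\Phi_s|\le|\nu|,\qquad
\int_{\Lambda\cap\{|\beta|\le R\}}\omega_{\lambda_s}^n\le C(1+R)^n .
\end{equation}
By continuity we may omit the finitely many $s$ for which $\lambda_t+s\nu$ is
singular. On each remaining interval, $\lambda_t+s\nu$ is dominant for one
Borel subalgebra $\g b_{x'}\supset\g c$. The point $x'$ is adapted, and
$\g n_{x'}\cap\g m=\g n_x\cap\g m$. Define $\lambda'_s=a'_s+i\eta'$ by
$(\lambda'_s)_{x'}=\ell_s$. Then $a'_s\in\cham$ and
$\M_{\lambda'_s}=\M_{\lambda_s}$.

By (\ref{levi}), both $Z_\eta$ and $Z_{\eta'}$ are induced from the cotangent
bundle of the flag variety of $\g m$. The resulting isomorphism
$Z_\eta\simeq Z_{\eta'}$ is independent of $s$, commutes with $\beta$, and
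carries $\Lambda$ to $\Lambda(x',\eta_x)$. Since $\beta$ is generically
injective, it is the isomorphism given by Lemma \ref{ident}. Now
(\ref{bounds}) follows from Lemma \ref{est}(2),(3) and Lemma \ref{growth}(1),
applied on $Z_{\eta'}$.

At $s=0$ we get $\Phi_0(\Lambda)\subset\Omega_{\lambda_0}\cap i\g g_\R$. Both
sides are closed submanifolds of real dimension $2n$, so $\Phi_0(\Lambda)$ is a
union of connected components of the right side. It contains
$\Phi_0(x,\eta_x)=\ell_0$. The group $K_\R$ acts transitively on the components
of $\Lambda$ and on those of $G_\R\cdot\ell_0$. Therefore $\Phi_0$ maps
$\Lambda$ diffeomorphically onto $G_\R\cdot\ell_0$. This is a case of the
correspondence of \cite{Ve}, \cite{Bq2}. By (\ref{onp}), $\Phi_0$ carries
$\omega_{\lambda_0}^n/((2\pi)^nn!)$ to the Liouville measure.

Next we move all the contours $\Phi_s(\Lambda)$ into $\Omega_\lambda$ by means
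of W.~Rossmann's twisted moment map. Put
$\g n=(\g n_x\cap\g m)\oplus(\g n_P\otimes\C)$, so that $\g c\oplus\g n$ is a
Borel subalgebra. Each $\xi\in\Omega_{\lambda_s}$ has the form
$\Ad(u)(\ell_s+Y)$ with $u\in U$ and $Y\in\g n$, and $u$ is unique modulo the
centralizer of $\g c$. Define
$$
J_s(\xi)=\xi+(1-s)\Ad(u)\nu=\Ad(u)(\ell_1+Y)\in\Omega_\lambda,
\qquad H_s=J_s\circ\Phi_s .
$$
The map $(s,\xi)\mapsto J_s(\xi)$ is smooth and semialgebraic on a closed set,
so its first derivatives grow at most polynomially. The same holds for the
Euclidean norm of $\sigma$ on $\Omega_\lambda$.

The holomorphic form $\hat\phi\,\sigma^n$ has top degree on $\Omega_\lambda$,
so it is closed. Choose a smooth function $\chi$ equal to $1$ on $[0,1]$ and to
$0$ on $[4,\infty)$, and put $\chi_R=\chi(|\beta|^2/R^2)$. By Stokes' theorem,
\begin{equation} \label{stokes}
\int_\Lambda\chi_R\,H_1^*(\hat\phi\,\sigma^n)
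-\int_\Lambda\chi_R\,H_0^*(\hat\phi\,\sigma^n)
=\pm\int_{[0,1]\times\Lambda}d\chi_R\wedge H^*(\hat\phi\,\sigma^n).
\end{equation}
Measure tangent vectors to $\{s\}\times\Lambda$ in the metric of
$\M_{\lambda_s}$. The volume form of $\Lambda$ is then
$\omega_{\lambda_s}^n/n!$. By (\ref{dT}) and (\ref{bounds}), the differentials
$dH_s$ and $d\chi_R$ and the velocity $\partial_sH_s$ are bounded by a
polynomial in $|\beta|$, uniformly in $s$ and in $R\ge1$. Also $\re H_s$ is
bounded and $|H_s|\ge|\beta|-|\nu|$. So $\hat\phi\circ H_s$ decays faster than
any power of $|\beta|$. The last integrand in (\ref{stokes}) is supported where
$R\le|\beta|\le2R$. By the volume bound in (\ref{bounds}), its integral tends
to $0$ as $R\to\infty$.

It remains to identify the two ends. We have $H_1=\Phi_\lambda$, so
$H_1^*\sigma=\omega_\lambda$ by (\ref{onp}). For $s=0$, write a point of
$G_\R\cdot\ell_0$ as $\Ad(km)(\ell_0+Y)$ with $k\in K_\R$, $m\in M_\R$ and
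$Y\in i\g n_P$. The corresponding $u$ is $k$ times an element centralizing
$\g a$. So $J_0$ adds $\Ad(k)\nu$, and it sends this point to
$\Ad(km)(\ell_1+Y)$. By (\ref{sigma}), the pullbacks of $J_0^*\sigma$ and
$\sigma$ differ by a multiple of $d\langle\nu,(km)^{-1}d(km)\rangle$. This
vanishes, because $M_\R$ fixes $\nu$ and $\nu$ is orthogonal to $\g k$ and
$\g m$. Thus $H_0^*\sigma=\omega_{\lambda_0}$. Divide (\ref{stokes}) by
$(2\pi)^nn!$ and let $R\to\infty$. We find that
$\hat m(\Lambda,\lambda)(\phi)$ is the integral of $\hat\phi\circ J_0$ against
the Liouville measure of $G_\R\cdot\ell_0$. This is (\ref{S}).
\end{proof}

We can now prove (\ref{formula}). Let $\lambda=a+i\eta$, $\zeta$ and $\pi_L$ be
attached to $\pi$ as in the previous section. Let $Q$ be a
$(K_\C\cap L_\C)$-orbit in $\B_L$, and let $x\in Q$ be adapted. Then
$\eta_x=\zeta\in\g a_\R$. Lemma \ref{limit} for the group $L_\R$ gives $\kappa$
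and a cycle $\Sigma_Q\subset T^*\B_L$. For small real $s\ne0$, the element
$\zeta+s\kappa$ is generic for $\g g$. The variety $\Lambda(x,\zeta+s\kappa)$
is obtained by applying $\Ind$ to the variety $\Lambda(x,s\kappa)$ of $L_\R$.
Since (\ref{levi}) is an isomorphism near $Z_\eta$,
\begin{equation} \label{indlimit}
\Ind\Sigma_Q=\lim_{s\to0}\Lambda(x,\zeta+s\kappa).
\end{equation}
Apply Proposition \ref{key} to $\Lambda(x,\zeta+s\kappa)$, with an arbitrary
$a'\in\cham$ in place of $a$. Let first $s\to0$ and then $a'\to a$.
By Lemma \ref{growth} and the continuity in (A),
\begin{equation} \label{standard}
\hat m(\Ind\Sigma_Q,\lambda)=S(x,\lambda).
\end{equation}

Let $\g M$ be the irreducible module on $\B_L$ with $\Gamma(\g M)=\pi_L$. Write
$\g M=\sum_j n_j\,\g I(Q_j,\tau_j)$ in the Grothendieck group, and choose
adapted points $x_j\in Q_j$. By (A), (B) and induction in stages,
$\theta_\pi=\sum_j n_jS(x_j,\lambda)$. Characteristic cycles are additive, so
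$Ch(\pi)=\sum_j n_j\Ind\Sigma_{Q_j}$. Now (\ref{standard}) gives
(\ref{formula}). Note that all standard modules are represented on the one
space $Z_\eta$, with the same $\Phi_\lambda$ and $\omega_\lambda$. This is why
the negative coefficients $n_j$ cancel in the measure itself.

\vskip5pt

We turn to the four properties. By (B) we can choose $(Q,\tau)$ so that
$\Gamma(\g I(Q,\tau))$ has the character of the standard representation with
Langlands quotient $\pi_L$. Then the $\g p$-component of $a_x$ is
$K_\R$-conjugate to $\nu_\pi$ for adapted $x\in Q$. Since $\Gamma$ is exact,
$\g M$ is a composition factor of $\g I(Q,\tau)$. Hence
$0\le Ch(\pi)\le\Ind\Sigma_Q$.

(1) By (\ref{indlimit}), the degree of $Ch(\pi)$ is bounded independently of
$\pi$. So the estimate follows from Lemma \ref{growth}(1). Positivity and
invariance are clear from (\ref{measure}).

(2) The cycle $Ch(\pi)$ lies over $\overline{K_\C\cdot x}$, so the inclusion
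follows from Lemma \ref{est}(3). Let $\lambda$ be regular. Then
$\lambda\in\mathcal P$, and by Lemma \ref{ident} the limits in Lemma \ref{pot}
give the smooth $\Phi_\lambda$ and $\omega_\lambda$. So the support of $m_\pi$
is the whole image of $Ch(\pi)$. Moreover $a$ is regular for $\g l$, so $\g M$
has support $\overline Q$, and $Ch(\pi)$ contains $(x,\eta_x)$. Finally,
$\Phi_\lambda(x,\eta_x)=\lambda_x$ has real part conjugate to $\nu_\pi$.

(3) The K\"ahler form for the complex structure of $\Omega_\lambda$ is
$\omega_3$. By (\ref{onp}) it vanishes on the cycle, and the holomorphic volume
form $\sigma^n/n!$ restricts to $\omega_\lambda^n/n!$. The latter is the
Riemannian volume form of an $I_1$-holomorphic cycle. Such a cycle minimizes
volume under compactly supported homologies, by Wirtinger's inequality.

(4) For a point of $Z_\eta^{\g p}$, the semisimple part of $\beta$ lies in
$\g p\cap G_\C\cdot\zeta=K_\C\cdot\zeta$. So $Z_\eta^{\g p}$ is induced from the
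union of the conormal bundles of the orbits $Q\subset\B_L$. By Lemma
\ref{limit}, the cycles $\Ind\Sigma_Q$ form a basis of the invariant cycles of
dimension $n$. In view of (\ref{standard}), it remains to see that the
corresponding distributions $S(x,\lambda)$ are linearly independent.

This is the usual argument for standard characters. The distribution
$S(x,\lambda)$ vanishes on the Cartan subalgebras which are not conjugate into
$\g m\oplus\g a$. On $\g c_\R$ its numerator is a non-zero combination of the
exponentials $e^{w\lambda_x}$, with $w$ in the real Weyl group. Points $x$ from
different orbits $Q$ are not $K_\R$-conjugate, since a conjugating element would
fix $\zeta$. As $\lambda$ is regular, two such points with the same $\g c$ give
disjoint sets of exponentials. So a linear relation is excluded by restricting
it to a Cartan subalgebra occurring in it with $\dim\g a$ minimal. \qed

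\section{Proof of Theorem \ref{uniform}}

By the mean value theorem and the decay of $\hat\phi$, we have for
$|\re\xi|\le R$
\begin{equation} \label{mvt}
\bigl|\hat\phi(\xi/R)-\hat\phi(i\im\xi/R)\bigr|
\le C_\phi\,\frac{|\re\xi|}R\,\bigl(1+|\xi|/R\bigr)^{-n-1}.
\end{equation}
To integrate this inequality we need a doubling property of $m_\pi$.

\begin{lem} \label{doubling}
There are constants $c\ge1$ and $C$, independent of $\pi$, such that
$m_\pi(B_{tR})\le Ct^n\,m_\pi(B_R)$ whenever $t\ge1$, $R>0$ and
$R\ge c|\lambda|$.
\end{lem}

\begin{proof}
Let $m$ be the image of $m_\pi$ under $\xi\mapsto\xi/R_0$, where $R_0>0$ and
$R_0\ge|\lambda|$. Then $|\re\xi|\le1$ on the support of $m$. The Fourier
transform $\theta=\hat m$ is an invariant eigendistribution with parameter
$\lambda'=\lambda/R_0$, and $|\lambda'|\le1$. For regular semisimple
$X\in\g g_\R$ put $D(X)=\prod_{\alpha>0}|\alpha(X)|$. By Harish-Chandra
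\cite{HC}, $\theta$ and $1/D$ are locally integrable functions, and
$\|\theta\|=\sup_{|X|\le1}D(X)|\theta(X)|$ is finite. We claim that
\begin{equation} \label{supnorm}
\|\theta\|\le C\int(1+|\xi|)^{-n-1}\,dm .
\end{equation}

The right side bounds $\theta$ as a distribution of order $n+1$ on any fixed
ball. Let $\g c_\R$ be a $\vartheta$-stable Cartan subalgebra. Conjugation
$G_\R\times\g c_\R\to\g g_\R$ is submersive at regular points. So the right side
also bounds $f=\theta\prod_{\alpha>0}\alpha$ as a distribution on a fixed small
ball in each component of the regular set of $\g c_\R$. On such a component,
$p(\partial)f=p(\lambda')f$ for all Weyl group invariants $p$. The solutions of
this system are entire functions, and they form a vector bundle of finite rank
over the space of parameters. So any two of the norms considered are equivalent
on solutions, uniformly for $|\lambda'|\le1$. Finally, each regular semisimple
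$X$ with $|X|\le1$ is conjugate to a point of norm at most $1$ in one of
finitely many such Cartan subalgebras. This proves (\ref{supnorm}).

For $t_0\ge1$ put $\Xi=\sup_{t\ge t_0}t^{-n}m(B_t)$. This is finite by Theorem
\ref{main}(1). Choose $\phi$ supported in the unit ball, with $\hat\phi\ge0$ on
$i\g g_\R$ and $\hat\phi\ge1$ on $i\g g_\R\cap B_1$. Since $D$ is homogeneous of
degree $n$, we have $|\theta(\phi_t)|\le Ct^n\|\theta\|$ for $t\ge1$.
By positivity of $m$ and (\ref{mvt}), for $t\ge t_0$,
$$
m(B_t)\le\int\hat\phi(i\im\xi/t)\,dm\le Ct^n\|\theta\|+Ct^{n-1}\,\Xi ,
$$
where $C$ does not depend on $t_0$. Fixing $t_0$ large, we get
$\Xi\le C\|\theta\|$. On the other hand, (\ref{supnorm}) gives
$\|\theta\|\le C\,m(B_c)+C\,\Xi/c$ for $c\ge t_0$. Fixing $c$ large, we get
$\Xi\le C\,m(B_c)$. Now take $R_0=R/c$.
\end{proof}

Integrate (\ref{mvt}) against $m_\pi$. On the support of $m_\pi$ we have
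$|\re\xi|\le|\nu_\pi|\le R$. By Lemma \ref{doubling},
$\int(1+|\xi|/R)^{-n-1}dm_\pi\le C\,m_\pi(B_R)$. This proves (\ref{error}).
If $\pi$ is unitary, then $|\nu_\pi|\le|\rho|$, where $\rho$ is the half sum of
the positive roots (\cite{BW}, IV.5.2).

For the last assertion, note that $\theta_{\pi_j}\ne0$. So
$m_{\pi_j}(B_{R_j})>0$ by Lemma \ref{doubling}. Let $m_j$ be the image of
$m_{\pi_j}/m_{\pi_j}(B_{R_j})$ under $\xi\mapsto\xi/R_j$. Then $m_j(B_1)=1$ and
$m_j(B_t)\le Ct^n$ for $t\ge1$. Along a subsequence, $\lambda_j/R_j$ converges
to some $\lambda_\infty$, and $m_j$ converges weakly to a positive measure $m$
with $m(B_1)\ge1$. The uniform growth bound gives $\hat m_j\to\hat m$.
Since $|\nu_{\pi_j}|/R_j\to0$, the measure $m$ is carried by
$\Omega_{\lambda_\infty}\cap i\g g_\R$, which is a finite union of
$G_\R$-orbits. Its Fourier transform is invariant, so $m$ is invariant. \qed

\section{An example: the group $SL(2,\R)$}

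Let $G_\R=SL(2,\R)$ and $\langle X,Y\rangle=\frac12\operatorname{tr}XY$.
We identify $\lambda=a+i\eta$ with a complex number, so that
$\Omega_\lambda=\{\langle\xi,\xi\rangle=\lambda^2\}$ and the representation of
dimension $N$ has $\lambda=N$. Let $e\in i\g k_\R$ be a unit vector.

Consider a point of $Z_\eta^{\g p}$ with $\beta\ne0$. Then $T_2(0)=\varrho u$,
where $\varrho>0$ and $u\in\g p_\R$ is a unit vector. Write $A=ye+v$ with
$v\in\g p_\R$. The products $\langle T_j,T_k\rangle$, $j\ne k$, are constant in
$t$. Hence $v=(a\eta/\varrho)\,u$, and $\Phi_\lambda=ye+(a\eta/\varrho+i\varrho)u$.
So the image of $Z_\eta^{\g p}$ is the surface
$$
\xi=y\,e+\sqrt{\lambda^2-y^2}\;u,\qquad y\in\R,\quad u\in\g p_\R,\quad |u|=1 .
$$
The zero section, which occurs for $\eta=0$, gives the part $|y|\le\lambda$.
Since $y$ is the moment map of $K_\R$, the measure (\ref{measure}) is
$\frac12\,dy\,du$, where $du$ is the invariant probability measure on the
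circle.

For imaginary $\lambda\ne0$ the surface is the one-sheeted hyperboloid of the
unitary principal series. For real $\lambda>0$ it breaks into three pieces.
The pieces $\pm y\ge\lambda$ are the two real elliptic orbits, and the piece
$|y|\le\lambda$ is a sphere of mass $\lambda$ joining their vertices. When
$\lambda$ is an integer, these pieces give the two discrete series
representations and the representation of dimension $\lambda$.

The complementary series, $0<\lambda<1$, has no real coadjoint orbit in the
usual orbit method. Its measure is the sum of all three pieces. As
$\lambda\to1$, the mass of the sphere tends to $1$, and the sphere becomes the
measure of the trivial representation.

\end{document}
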